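\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
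\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\title[Supersingular curves of genus $4$]{On the Irreducible Components of the Locus of Supersingular Curves of Genus $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in every characteristic $p\geqslant 5$ the Torelli locus cuts each irreducible component of the supersingular locus of $\cA_4$ in an irreducible threefold. The number of components of the supersingular locus of $\cM_4$ is therefore the quaternion hermitian class number $H_4(1,p)$. All other Newton strata of $\cM_4$ are shown to be irreducible.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We work over an algebraically closed field $k$ of characteristic $p\geqslant 5$. We write $\cM_g$ for the moduli space of smooth curves of genus $g$, $\cA_g$ for that of principally polarized abelian varieties, and $\cS_g\subset\cA_g$ for the supersingular locus. The number of irreducible components of $\cS_g$ is a class number. This is due to Deuring for $g=1$, to Katsura and Oort \cite{KO1,KO2} for $g=2,3$, and to Li and Oort \cite{LO} in general. In contrast, Chai and Oort \cite{CO} proved that all other Newton strata of $\cA_g$ are irreducible. For $g\leqslant 3$ Jacobians form an open subset of $\cA_g$, so these theorems also describe the Newton strata of $\cM_g$.

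Genus $4$ is the first case in which the Torelli locus $\cT$, the closure of the set of Jacobians, is a proper subvariety. Here much less is known. Kudo, Harashita and Senda \cite{KHS} proved that the supersingular locus $\cM_4^{\rm ss}$ is non-empty. Pries \cite{Pri} gave another proof, noted that its components have dimension at least $3$, and asked whether equality always holds. Harashita \cite{Har2} found a component of dimension $3$. Dragutinovi\'c answered the question of Pries in characteristic $2$ \cite{Dra1}, and showed that in odd characteristic the generic curve on each component has no automorphisms \cite{Dra2}. To our knowledge the components themselves have not been determined in any odd characteristic.

How many components does $\cM_4^{\rm ss}$ have? Let $H_4(1,p)$ be the class number of the non-principal genus of quaternion hermitian lattices of rank $4$. It counts the isomorphism classes of superspecial abelian fourfolds $X$ with a polarization whose kernel is the Frobenius kernel $X[F]$, see \cite[Chapter 4]{LO}. Our main result (Theorem \ref{ThmMain} below) is:

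\begin{thmA}
Let $p\geqslant 5$.
\begin{enumerate}
\item[i)] For every irreducible component $\cS$ of $\cS_4$, the intersection $\cS\cap\cT$ is irreducible of dimension $3$. Its general point is the Jacobian of a smooth curve with $a$-number $1$, and the intersection is transversal there.
\item[ii)] The map $\cS\mapsto\cS\cap\cM_4$ is a bijection from the components of $\cS_4$ to those of $\cM_4^{\rm ss}$. Hence $\cM_4^{\rm ss}$ has exactly $H_4(1,p)$ irreducible components.
\end{enumerate}
\end{thmA}

By the mass formula \cite{Yu}, this number is at least $(p^2-1)(p^6-1)/696729600$. From Theorem A we deduce the analogue of the Chai--Oort theorem (Theorem \ref{ThmOther}):

\begin{thmB}
For $p\geqslant 5$, every non-supersingular Newton stratum of $\cM_4$ is irreducible and has the same codimension as the corresponding stratum of $\cA_4$.
\end{thmB}

The arguments use $p\geqslant 5$ in several places, and we make no claim for $p=2,3$.

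The idea of the proof is the following. A component $\cS$ is swept out by a three-parameter family of Moret-Bailly lines. On the generic line the Schottky form, which defines $\cT$, is a polynomial of degree $8(p-1)$, and the main task is to show that this polynomial is irreducible. We find a superspecial product $E\times A'$ in $\cS$, and compare the normal directions of $\cS$ along $\cA_1\times\cA_3$ with the canonical images of curves of genus $3$. Since these images contain no line, every component of $\cS\cap\cT$ is forced to pass through $E\times A'$. The problem can then be decided from the leading term of the Schottky form at that point.

Section 2 collects what we need about Dieudonn\'e modules, Moret-Bailly lines and the Schottky form. In Section 3 we parametrize the components of $\cS_4$. Theorem A is proved in Section 4 and Theorem B in Section 5.

\section{Preliminaries}
From now on all abelian varieties carry a symplectic level $3$ structure, unless stated otherwise, so that $\cA_g$ is a smooth variety. Its tangent space at $A$ is $\Sym^2\Lie A$. We write $\lambda$ for the determinant of the Hodge bundle. Products are always products of polarized abelian varieties.

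\subsection{Dieudonn\'e modules}
We use covariant Dieudonn\'e modules over $W=W(k)$. If $M$ is the module of $A$, then $\Lie A=M/VM$. A polarization gives an alternating form with $\langle Fx,y\rangle=\sigma\langle x,Vy\rangle$, and $M^\vee$ denotes the dual lattice. Put $\varrho=V^{-1}F$. The module $M$ is superspecial if and only if $\varrho M=M$. In that case $\varrho$ defines an $\mathbb F_{p^2}$-structure on $M/VM$, and we call the $\varrho$-stable subspaces \emph{rational}.

Let $A$ be principally polarized. Put
$$\fa(A)=\{v\in M/VM : Fv\in VM\},\qquad \beta(x,v)=\langle x,Fv\rangle \bmod p,$$
where $x\in\Lie A$ and $v\in\fa(A)$. The space $\fa(A)$ has dimension $a(A)$, and its lines are the Lie algebras of the subgroups $\alpha_p\subset A$. We call $v\in\fa(A)$ \emph{isotropic} if $\beta(v,v)=0$. The form $\beta$ of a product is the orthogonal sum of the forms of the factors.

If $A$ is superspecial, then $\beta(x,v)=\sum x_iv_i^p$ in suitable coordinates \cite[6.1]{LO}. The isotropic directions then form the smooth Hermitian hypersurface of degree $p+1$. For $g=4$ all lines on it are rational.

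\begin{lem}\label{LemCyclic}
Let $N$ be a superspecial Dieudonn\'e module of rank $2g$. Call $\xi\in N$ \emph{general} if $\xi,\varrho\xi,\ldots,\varrho^{g-1}\xi$ span $N/FN$.
\begin{enumerate}
\item[i)] If $\xi$ is general, then $M=W[F,V]\xi$ has $a$-number $1$, has colength $g(g-1)/2$ in $N$, and contains $F^{g-1}N$. The smallest superspecial lattice containing $M$ is $N$.
\item[ii)] Every supersingular Dieudonn\'e module with $a$-number $1$ arises in this way.
\end{enumerate}
\end{lem}
\begin{proof}
This is standard, see \cite{LO}. For $j<g$ the elements $F^iV^{j-i}\xi$ form a basis of the image of $M\cap F^jN$ in $F^jN/F^{j+1}N$, which gives i). For ii) take a generator $\xi$ of $M$ and $N=\sum_i\varrho^iM$.
\end{proof}

\subsection{Moret-Bailly lines}
Let $Y$ be an abelian variety of dimension $g$ with a polarization whose kernel $G$ is isomorphic to $\alpha_p^2$. The quotients of $Y$ by the subgroups $\alpha_p\subset G$ form a principally polarized family over $\PP(\Lie G)=\PP^1$. We call such a family a \emph{line}. Its \emph{direction} at a member $A=Y/\alpha_p$ is $\Lie(G/\alpha_p)\subset\fa(A)$.

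The construction is due to Moret-Bailly \cite{MB} for $g=2$; for higher dimension see \cite{LO} and \cite[Section 6]{BPZ}. For $g=3$, part iii) of the next lemma is contained in Pieper's computation of the Kodaira--Spencer map of the Li--Oort families \cite[Section 3.2]{Pie}. There the tangent spaces of $\cS_3$ are compared with the canonical conic of a hyperelliptic curve.

\begin{lem}\label{LemLine}
\begin{enumerate}
\item[i)] Lines through $A$ correspond bijectively to isotropic directions $v$. The image of $\Lie Y$ in $\Lie A$ is $\{x:\beta(x,v)=0\}$.
\item[ii)] On a line, the image of $\Lie Y$ in $\Lie A$ is a subbundle $\cO(1)\oplus\cO^{g-2}$ with quotient $\cO(-p)$. The summand $\cO(1)$ is the direction. In particular $\deg\lambda=p-1$.
\item[iii)] At a point with direction $v$, the Kodaira--Spencer map of the line has image $k v^2$.
\item[iv)] If $g\geqslant2$ and $A$ has $p$-rank $0$ and $a$-number $1$, then exactly one line passes through $A$.
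\end{enumerate}
\end{lem}
\begin{proof}
i) Lift $v\in\fa(A)$ to $M$. Put $M^+=M+WV^{-1}v$. Its dual is $M^-=\{x\in M:\langle x,Fv\rangle\in pW\}$, which contains $FM+VM$. The self-dual module $M^+/M^-$ is killed by $V$, or equivalently by $F$, if and only if $v\in M^-$. In that case $M^-$ is the module of $Y$.

ii) The tautological subgroup has Lie algebra $\cO(-1)\subset\cO^2$. The cokernel of $\Lie Y\to\Lie A$ is its Frobenius twist.

iii) The forms pulled back along $A\to Y/G$ are horizontal, and they make up the annihilator of $v$. A symmetric tensor killed by these forms is a multiple of $v^2$. The Kodaira--Spencer map is non-zero, since by rigidity a homomorphism between constant abelian schemes over the dual numbers is constant.

iv) Here $M^-=FM+VM$, since both have colength one. If $v\notin M^-$, then $v$ generates $M$. As $Fv\in VM$, this forces $g=1$.
\end{proof}

\subsection{The Schottky form}
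Schottky's polynomial in theta constants defines a section $J$ of $\lambda^8$ on the moduli stack of abelian fourfolds over $\mathbb Z[1/2]$. Over $\mathbb C$ its divisor is the Torelli locus \cite{Igu,Fre}. By \eqref{EqPoincare} below, $J$ is non-zero modulo $p$, so its divisor is flat at $p$. The Torelli map on curves of compact type is proper. Hence $\cT$ is the zero set of $J$ over $k$ as well. The indecomposable points of $\cT$ are the Jacobians of smooth curves.

\begin{lem}\label{LemCone}
Let $A$ be the Jacobian of a smooth curve of genus $4$. The directions $v$ for which $v^2$ lies in the tangent cone of $\cT$ at $A$ form a surface in $\PP(\Lie A)$ of degree at most $4$. This surface contains no plane.
\end{lem}
\begin{proof}
We use the local Torelli theorem of Oort and Steenbrink \cite{OS}. If the curve is not hyperelliptic, $\cT$ is smooth at $A$ and the surface is the quadric containing the canonical curve.

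If the curve is hyperelliptic, the germ of $\cT$ is the quotient $\mathbb A^7\times(\mathbb A^2/\pm1)$ of the deformation space by the involution. Its singular locus is the hyperelliptic locus, whose conormal space is spanned by the quadrics $q_1,q_2,q_3$ through the twisted cubic. So the surface is defined by a non-zero quadratic form in $q_1(v),q_2(v),q_3(v)$. The fibers of $(q_1:q_2:q_3)$ are the secants of the cubic, and any plane meets a general secant outside the cubic. Thus every plane dominates $\PP^2$, and none lies in the surface.
\end{proof}

At a product we use formal coordinates $\tau=(\tau_{ij})$ which are eigenvectors for the automorphisms $-1$ of the factors. Their linear parts are the entries of a tensor in $\Sym^2\Lie A$. The sign $\doteq$ means equality up to a unit, and $E,E_i$ denote elliptic curves. Put
$$\Phi(P_1,P_2,P_3)=P_1^2P_2^2+P_1^2P_3^2+P_2^2P_3^2-2P_1P_2P_3(P_1+P_2+P_3).$$

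\begin{lem}\label{LemSchottky}
\begin{enumerate}
\item[i)] At $E_1\times E_2\times E_3\times E_4$ we have
\begin{equation}\label{EqPoincare}
J\doteq\Phi(\tau_{12}\tau_{34},\,\tau_{13}\tau_{24},\,\tau_{14}\tau_{23})+(\text{terms of degree}>8).
\end{equation}
\item[ii)] Along $\cA_1\times\cA_3$, with normal coordinates $Z=(\tau_{12},\tau_{13},\tau_{14})$, we have
\begin{equation}\label{EqChi}
J\doteq\chi_{A'}(Z)+O(Z^6),
\end{equation}
where $\chi_{A'}$ is a quartic form on $\Lie A'$ with values in $\lambda^8$, depending on $A'\in\cA_3$. The section $\chi$ vanishes to order at least $2$ at decomposable $A'$.
\item[iii)] If $A'$ is a non-hyperelliptic Jacobian, $\chi_{A'}$ is an equation of the canonical quartic. Near a hyperelliptic Jacobian, $\chi\doteq q^2-\vartheta G$. Here $q$ specializes to the canonical conic, $G$ does not vanish identically on this conic, and $\vartheta$ is an equation of the hyperelliptic locus whose differential is a non-zero multiple of $q$.
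\item[iv)] Let $A''$ be the Jacobian of a smooth curve of genus $2$. At $E_1\times E_2\times A''$, give weight $2$ to $\tau_{12}$ and weight $1$ to $x=(\tau_{13},\tau_{14})$ and $y=(\tau_{23},\tau_{24})$. Then all terms of $J$ have weight at least $8$. The part of weight $8$, with the other coordinates set to zero, is a form $K(\tau_{12},x,y)$ of bidegree $(4,4)$, where $\tau_{12}$ has bidegree $(1,1)$. For every $v\neq0$ in $\Lie A''$, the polynomial $K(\tau_{12},v,v)$ is non-zero.
\end{enumerate}
\end{lem}
\begin{proof}
Over $\mathbb C$, i) is Poincar\'e's asymptotic relation in the form given by Igusa \cite{Igu}. The omitted factor is the product of the four discriminants $\Delta(E_i)$ and a unit of $\mathbb Z[1/2]$. Part ii) is in \cite[Sections 4 and 5]{CFG2}, with $\chi=\chi_{4,0,8}$ and the factor $\Delta(E)$. There is no term of degree $5$ because $J$ is even in $Z$. Both statements can be reduced modulo $p$. Comparing them, we find that near $E_2\times E_3\times E_4$
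\begin{equation}\label{EqChiPhi}
\chi(Z_2,Z_3,Z_4)\doteq\Phi(\tau_{34}Z_2,\tau_{24}Z_3,\tau_{23}Z_4)+(\text{terms of degree}>4\text{ in }\tau).
\end{equation}

iii) Consider $\cM_3$ over $\mathbb Z_{(p)}$. The universal deformation of a hyperelliptic curve has the form $q=ty$, $y^2=G$ in $\PP(1,1,1,2)$. The involution changes the sign of $t$, and $\vartheta=t^2$ is a coordinate on $\cA_3$ with differential proportional to $q$ \cite{OS}. So the line of equations of the canonical quartic extends to a line subbundle on all of $\cM_3$, generated by $q^2-\vartheta G$ near hyperelliptic curves.

In characteristic $0$, the form $\chi$ is the universal quartic times a square root of $\chi_{18}$ \cite{CFG2}. It therefore generates this subbundle away from the hyperelliptic locus. If it failed to generate at some point, its zero divisor would contain the hyperelliptic locus or the special fiber. In both cases $\chi\bmod p$ would vanish on the hyperelliptic divisor, whose closure contains products of three elliptic curves. This contradicts \eqref{EqChiPhi}, because $(\tau_{34}\tau_{24})^2$, $(\tau_{34}\tau_{23})^2$ and $(\tau_{24}\tau_{23})^2$ have no common factor.

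iv) The assertions on weight and bidegree follow by applying ii) to $E_1$ and to $E_2$. Over $\mathbb C$, attach two elliptic tails to a curve of genus $2$ at points $P,P'$, and smooth the nodes with parameters $t,t'$. Let $\omega$ be the vector of holomorphic differentials and $B$ the fundamental bidifferential. By \cite[Chapter III]{Fay}, up to constants and terms of higher order,
$$x=t\,\omega(P),\qquad y=t'\omega(P'),\qquad \tau_{12}=tt'B(P,P').$$
Let $f$ be the binary sextic of the curve and $f(x,y)$ its polarization of bidegree $(3,3)$. Klein's formula for $B$ says that $\tau_{12}$, after scaling and adding a bilinear form in $x,y$, equals
$$\bigl(f(x,y)\pm\sqrt{f(x)f(y)}\bigr)/\det(x,y)^2.$$
These two values are the roots of an irreducible form of bidegree $(4,4)$, so $K$ is a multiple of that form. Consequently $K=K_2\tau_{12}^2+K_1\tau_{12}+K_0$, where $K_2$ is a multiple of $\det(x,y)^2$ and
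\begin{equation}\label{EqKummer}
K_1^2-4K_2K_0=h(x)h(y),\qquad h(v)=K_1(v,v).
\end{equation}
These properties do not depend on the coordinates, and they persist modulo $p$.

Up to the factor $\Delta(E_1)\Delta(E_2)$, the sextic $h$ is a cusp form of weight $(6,8)$. Over $\mathbb C$ it is thus a constant multiple of $\chi_{10}f$ \cite{CFG1}. It is non-zero modulo $p$, by \eqref{EqPoincare} and $\Phi(P_1,P,P)=P^4-4P_1P^3$. Hence $h/f$ has no zero on $\cM_2$ over $\mathbb Z_{(p)}$, and at $A''$ the sextic $h$ has six simple roots.

Suppose that $h(v)=K_0(v,v)=0$, and expand \eqref{EqKummer} at the point $(v,v)$ of $\PP^1\times\PP^1$. The quadratic term of the left side is a square. That of the right side is a product of two independent linear forms. This is a contradiction.
\end{proof}

\section{The components of $\cS_4$}
\subsection{A parametrization by cones}
We rearrange the flag type quotients of \cite[Chapter 9]{LO} into a family of cones; see \cite{Har1,vdGH} for closely related descriptions. Fix a superspecial fourfold $X$ with a polarization $\eta$ whose kernel is $X[F]$. Its module $\Lambda$ satisfies $\Lambda^\vee=F^{-1}\Lambda=V^{-1}\Lambda$, and $\langle\cdot,\cdot\rangle$ induces a symplectic form on $\Lie X$.

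Let $\cQ$ be the Grassmannian of Lagrangian planes $\fh\subset\Lie X$, a smooth quadric threefold. Dividing $X$ by the subgroup of $X[F]$ with Lie algebra $\fh$ gives a principally polarized fourfold $A_\fh$. Its module $M$ satisfies $\Lambda\subset M\subset\Lambda^\vee$ and $VM/V\Lambda=\fh$. Put
$$L=\Lambda/VM=\Lie X/\fh\subset\Lie A_\fh.$$
This is a totally isotropic subspace of $\fa(A_\fh)$. The lines of the quadric $\cQ$ through $\fh$ are the Moret-Bailly lines with direction in $L$. More precisely, the Lagrangians containing $\kappa\in\fh$ form the line with direction $\kappa^\perp/\fh$. We have $a(A_\fh)=2+\dim(\fh\cap\varrho\fh)$, so $A_\fh$ is superspecial exactly when $\fh$ is rational.

Consider
$$D=\{(\fh,[\kappa]) : 0\neq\kappa\in\fh\cap\varrho\fh\}.$$
In a rational chart of $\cQ$, the plane $\fh$ is the graph of a symmetric $2\times2$ matrix $S$, and $D$ is given by $(S-S^{(p^2)})\kappa=0$. The map $S\mapsto S-S^{(p^2)}$ is \'etale. Hence $D$ is a smooth surface, and $D\to\cQ$ contracts the curves over the rational points to ordinary double points. The image is an ample divisor, so $D$ is connected and therefore irreducible.

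Given a point of $D$, choose $y\in M$ such that $Fy$ lifts $\kappa$. Then $L+ky$ is a three-dimensional subspace of $\fa(A_\fh)$. For $t\in k$ and $u\in L$ one computes
$$\beta(ty+u,ty+u)=t\,\bigl(\gamma t^p+t^{p-1}a(u)+b(u)^p\bigr),$$
where $a(u)=\langle u,\kappa\rangle$, $b(u)=\langle\varrho^{-1}\kappa,u\rangle$ and $\gamma=\langle y,Fy\rangle$. Let $\Gamma\subset\PP(L+ky)$ be the plane curve
\begin{equation}\label{EqGamma}
\gamma t^p+t^{p-1}a+b^p=0,
\end{equation}
and let $w\in L$ span $\kappa^\perp/\fh=\{t=a=0\}$. If $[\kappa]$ is not rational, then $t,a,b$ are coordinates. In that case $\Gamma$ is irreducible of degree $p$, and every line of the plane through $w$ meets it in a single point. At all points with $t\neq0$ the curve is smooth, and its tangent passes through $w$.

These data are built from $\kappa$ by Teichm\"uller lifts and $\sigma^{\pm1}$. They therefore vary algebraically after pullback along a power of the Frobenius of $D$. We make this base change and keep the name $D$.

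\begin{definition}
Let $\cC\to D$ be the family of the curves $\Gamma$. It is flat, and $\cC$ is an irreducible threefold. Each point of $\cC$ determines a fourfold $A_\fh$ and an isotropic direction $v$, hence a line. These lines form a $\PP^1$-bundle $\cP\to\cC$ with a morphism $\varphi:\cP\to\cS_4$. The point $A_\fh$ of a line is its \emph{vertex}. The vertices form a section $T\subset\cP$.
\end{definition}

By Lemma \ref{LemLine} iii), the normal bundle of $T$ restricts to $\cO(-2)$ on each $\Gamma$.

\begin{prop}\label{PropParam}
\begin{enumerate}
\item[i)] On a general fiber of $\cP\to\cC$, every point other than the vertex has $a$-number $1$, and the corresponding polarized fourfold determines $(X,\eta)$.
\item[ii)] The map $\varphi$ is generically injective, and its image is a component of $\cS_4$.
\item[iii)] Every component of $\cS_4$ arises from some $(X,\eta)$.
\end{enumerate}
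\end{prop}
\begin{proof}
The points $[\kappa]$ fill the surface $\langle\kappa,\varrho\kappa\rangle=0$, which contains no rational plane. So for a general point of $\cC$, the element $\xi=V^{-1}v$ of $N=F^{-2}\Lambda$ is general in the sense of Lemma \ref{LemCyclic}. A self-dual lattice $M'\neq M$ in $M^+=M+W\xi$ contains an element of $\xi+M\subset\xi+FN$, and it has colength $6$ in $N$. By Lemma \ref{LemCyclic}, it has $a$-number $1$ and determines $N$. It then determines $\Lambda=F^2N$, the unique line through it, and the vertex $M=M^+\cap\Lambda^\vee$. This proves i). As $\cS_4$ has pure dimension $4$ \cite[Theorem 4.9]{LO}, it also proves ii).

By the same theorem, the module $M'$ of a general point of any component has $a$-number $1$. Write $M'=W[F,V]\xi\subset N$ as in Lemma \ref{LemCyclic}. The superspecial lattice $(F^3N)^\vee$ contains $M'$, hence $N$. Comparing lengths gives $N^\vee=F^3N$. Thus $\Lambda=F^2N$ satisfies $\Lambda^\vee=F^{-1}\Lambda$. The lattice $M=\Lambda+WF\xi+WV\xi$ is self-dual, and $y=V\xi$ defines a point of $D$. The direction $v=y$ is isotropic because $\langle V\xi,FV\xi\rangle\in pW$. The corresponding line contains $M'$, since $M'\subset M+W\xi$.
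\end{proof}

\subsection{Superspecial vertices}\label{SecVertex}
Let $A_0$ be a rational point of $\cQ$. Let $e\subset D$ be the curve over it, and $\cH\subset\cC$ the preimage of $e$. As $[\kappa]$ runs through $e$, the plane $\PP(L+ky)$ runs once through the planes containing $\PP(L)$, and $w$ runs once through $\PP(L)$. This has two consequences.
\begin{itemize}
\item The irreducible surface $\cH$ maps onto the Hermitian surface in $\PP(\Lie A_0)$, bijectively outside $\PP(L)$. We denote points of $\cH$ by their directions $v$.
\item A point of $\PP(\Lie A_0)\setminus\PP(L)$ determines a plane, hence $\kappa$ and $w$. If $[\kappa]$ is not rational, the point lies on the projective line $\overline{vw}$ for exactly one $v\in\cH$ outside $\PP(L)$.
\end{itemize}

Let $\varpi$ be a uniformizer of $D$ along $e$. By the local description of $D$, the maximal ideal of $A_0\in\cA_4$ pulls back to $(\eps)$, where $\eps=\varpi^{p^r}$ for some $r\geqslant0$. Modulo $\eps^2$, the matrix $S$ is $\eps$ times a matrix of rank one with kernel $\kappa$. The latter is tangent to the line with direction $w$. Let $s$ be a fiber coordinate on $\cP$ with $T=\{s=0\}$. After scaling, Lemma \ref{LemLine} iii) gives
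\begin{equation}\label{EqTangent}
\varphi^*\tau\equiv\eps\,w^2+s\,v^2\pmod{(\eps,s)^2}.
\end{equation}

If $A_0=E\times A_0'$, we write $v=(z,v')$ and $w=(w_1,w')$. The space $L$ does not contain $\Lie E$, which is not isotropic. It is not contained in $\Lie A_0'$, since the Hermitian curve contains no line. Hence $w_1\neq0$ for general $w$, and $w'$ moves along a line in $\PP(\Lie A'_0)$.

\begin{prop}\label{PropGood}
The quadric $\cQ$ has a rational point $A_0$ of one of the following types:
\begin{enumerate}
\item[(I)] $A_0=E\times A_0'$ with $A_0'$ indecomposable;
\item[(II)] $A_0=E_1\times E_2\times E_3\times E_4$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E_0$ be a supersingular elliptic curve, so that $X\cong E_0^4$ without polarizations. The lattice $\Hom(E_0,X)$ has rank $16$ and carries the positive definite quadratic form $\psi\mapsto\psi^t\eta\psi\in\mathbb Z$. All values are divisible by $p$, because $\eta\psi$ kills $E_0[F]$.

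The trace pairing of $\Hom(E_0,X)$ with $\Hom(E_0,X^t)$ has determinant $p^8$. The sublattice $\eta\Hom(E_0,X)$ has index $(\deg\eta)^2=p^8$. Dividing the form by $p$ therefore gives an even unimodular lattice of rank $16$. Both such lattices have roots, so there is a $\psi$ with $\psi^t\eta\psi=p$.

This $\psi$ does not kill $E_0[F]$, for otherwise the form attached to $E=E_0/E_0[F]$ would take the value $1$. The polarization of $Y=X/\psi(E_0[F])$ restricts to a principal polarization on $E$, so $Y=E\times Y'$. Thus $\cQ$ contains a rational line of the form $E\times\ell$, where $\ell$ is the line in $\cA_3$ attached to $Y'$.

If one of the $p^2+1$ rational points of $\ell$ is indecomposable, we have type (I). Otherwise pull $\chi$ back to $\Lie Y'$. Its coefficients are sections of $\cO(8(p-1))$ on $\ell$, with at least $2(p^2+1)>8(p-1)$ zeros by Lemma \ref{LemSchottky} ii). So they vanish, and at each point of $\ell$ the quartic $\chi$ vanishes on a line. By Lemma \ref{LemSchottky} iii), all points of $\ell$ are decomposable. Since $\cA_1$ and $\cM_2$ are affine, the complete curve $\ell$ contains a product of three elliptic curves. This product is superspecial and gives a point of type (II).
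\end{proof}

\begin{cor}\label{CorNonzero}
The form $J$ does not vanish identically on $D$. In particular the image of $\cQ$ is not contained in $\cT$.
\end{cor}
\begin{proof}
Put $s=0$ in \eqref{EqTangent}. For type (I), the leading term of $J$ is $\eps^4w_1^4\chi_{A_0'}(w')$. It is non-zero because $\chi_{A'_0}$ vanishes on no line. For type (II), it is $\Phi(1,1,1)\,\eps^8(w_1w_2w_3w_4)^4$, and $\Phi(1,1,1)=-3\neq0$.
\end{proof}

\section{Irreducibility}
Let $\cZ\subset\cP$ be the divisor of $\varphi^*J$. An irreducible component of $\cZ$ is \emph{horizontal} if it dominates $\cC$, and \emph{vertical} otherwise. On the generic fiber of $\cP\to\cC$, the form $J$ is a binary form $\theta$ of degree $8(p-1)$ over $k(\cC)$. The horizontal components correspond to its irreducible factors.

\subsection{Vertical components}
\begin{prop}\label{PropVertical}
The divisor $\cZ$ has no vertical component.
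\end{prop}
\begin{proof}
Suppose that all lines over an irreducible surface $\Sigma\subset\cC$ lie in $\cT$. By Corollary \ref{CorNonzero}, the image of $\Sigma$ in $D$ is a curve. So $\Sigma$ contains a component of $\Gamma$ over each point of this curve. There are three cases.

\emph{Case 1: at a general point of the curve, neither $\fh$ nor $[\kappa]$ is rational.} Then $a(A_\fh)=3$ and $\Gamma$ is irreducible of degree $p$. If $A_\fh$ were decomposable, it would have a superspecial factor. The isotropic directions would then be given by an equation $x_0^{p+1}+f(x_1,x_2)=0$. The group $\mu_{p+1}$ permutes the components of such a curve transitively, so none has degree $p$. Hence $A_\fh$ is the Jacobian of a smooth curve. The surface of Lemma \ref{LemCone} contains $\Gamma$. Since $p>4$, it contains the plane of $\Gamma$, a contradiction.

\emph{Case 2: $[\kappa]$ is a fixed rational point, and $\fh$ runs through the Lagrangians containing it.} We may take $\varrho\kappa=\kappa$ and use the same $y$ for all $\fh$. Then $b=-a$, and \eqref{EqGamma} splits into $p$ lines $a=a_0t$ with $a_0$ independent of $\fh$. The line belonging to $\Sigma$ is $\PP(\Lambda'/VM)$, where
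$$\Lambda'=\{ty+u : t\in W,\ u\in\Lambda,\ a(u)\equiv a_0t\}.$$
The lattice $\Lambda'$ does not depend on $\fh$. For rational $\fh$ it gives a line on a Hermitian surface, which is rational and totally isotropic. It follows that $\varrho\Lambda'=\Lambda'$ and $\Lambda'^\vee=F^{-1}\Lambda'$.

So $\Lambda'$ defines another pair $(X',\eta')$, with quadric $\cQ'$. The $A_\fh$ form a line in $\cQ'$, and $\Sigma$ parametrizes all lines of $\cQ'$ meeting it. These lines cover $\cQ'$. This contradicts Corollary \ref{CorNonzero} for $X'$.

\emph{Case 3: $\fh$ is a fixed rational point.} Then all lines through the superspecial point $A_0=A_\fh$ lie in $\cT$. For indecomposable $A_0$ this contradicts Lemma \ref{LemCone}. For $A_0$ of type (I) or (II), the leading term of $J$ on the line with direction $v$ is
\begin{equation}\label{EqLeading}
s^4z^4\chi_{A_0'}(v'),\qquad\text{respectively}\qquad -3s^8(z_1z_2z_3z_4)^4,
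\end{equation}
where $v=(z_1,\ldots,z_4)$ in the second case. This is non-zero for general $v$.

In the remaining case $A_0=A_1\times A_2$, where $A_1,A_2$ are surfaces and $A_2$ is indecomposable. Choose a line $\ell_i$ through $A_i$, attached to a surface $Y_i$. The quadric $\cQ'$ of $X'=Y_1\times Y_2$ contains $\ell_1\times\ell_2$. Its lines through $A_0$ sweep out a cone, which lies in $\cT$.

The line $\ell_1$ has $5p-5$ decomposable members \cite{MB}. So the ruling $\ell_1\times\{A_2\}$ contains a smooth point of the cone of the form $E_1\times E_2\times A_2$. Let $v_1=(z_1,z_2)$ and $v_2$ be the directions of $\ell_1$ and $\ell_2$ there. Since $v_1$ is isotropic, $z_1z_2\neq0$. The tangent space of $\cQ'$ at this point is $\Sym^2(kv_1+kv_2)$, and that of the cone is spanned by $v_1^2$ and $v_1v_2$.

Choose corresponding coordinates $t_1,t_2$ on the cone, with the ruling given by $t_2=0$. Give them weights $2$ and $1$. In the notation of Lemma \ref{LemSchottky} iv), up to terms of higher weight,
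$$\tau_{12}=z_1z_2t_1+\mu t_2^2,\qquad x=z_1t_2v_2,\qquad y=z_2t_2v_2$$
for some $\mu\in k$. By that lemma, the part of weight $8$ of $J$ on the cone is non-zero. This is a contradiction.
\end{proof}

\subsection{The normal directions along $\cA_1\times\cA_3$}
Let $A_0=E\times A_0'$ be a rational point of $\cQ$, and use the notation of Section \ref{SecVertex}. Let $c\in\cH$ be the generic point of the Hermitian curve $z=0$. It lies over the generic point of $e$. There the line $z=0$ does not pass through $w$, so it is transversal to $\Gamma$.

Thus the local ring $(R,\fm)$ of $\cC$ at $c$ is regular with parameters $\varpi,z$. Here $z$ is well defined modulo $\eps$, because the family of vertices is constant modulo $\eps$, and we choose a lift to $R$. Put $I=(\eps,z)$.

The fiber $\ell_c$ of $\cP$ over $c$ is a family $E\times A'_s$, where $A'_s$ is the line through $A_0'$ with generic direction $v'$. By Lemma \ref{LemCyclic}, applied as in Proposition \ref{PropParam}, we have $a(A'_s)=1$ away from the vertex. In particular $A'_s$ is indecomposable there. Let $\cN=\cO(1)\oplus\cO\subset\Lie A'_s$ be the subbundle of Lemma \ref{LemLine} ii).

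\begin{lem}\label{LemNormal}
\begin{enumerate}
\item[i)] There are sections $n_1,n_2$ of $\cN$, forming a basis away from the vertex, such that along $\ell_c$
$$\varphi^*J\doteq\chi_{A'_s}(\eps n_1+zn_2)\pmod{\fm I^4}.$$
\item[ii)] Every component of $\cZ$ either contains $\ell_c$ or meets it exactly in the vertex.
\end{enumerate}
\end{lem}
\begin{proof}
i) Over $R/I$ the subgroup $\alpha_p$ with direction $v$ lies in $A_0'$. So the restriction of $\varphi$ to $R/I$ factors through $\cA_1\times\cA_3$. The normal bundle of this locus is $\Lie E\otimes\Lie A'_s$, and $\Lie E$ is constant. Modulo $\fm I$, the normal component of $\varphi$ is therefore $\eps n_1+zn_2$, for global sections $n_1,n_2$ of $\Lie A'_s$ on $\ell_c$. They lie in $\cN$, because the quotient $\cO(-p)$ has no sections.

By \eqref{EqTangent}, the section $n_2$ vanishes at the vertex and has derivative $v'$ there. So it is a non-zero section of $\cO(1)$ and has no other zero. The value of $n_1$ at the vertex is $w_1w'$. This is not a multiple of $v'$, since otherwise the general plane through $\PP(L)$ would contain the point $\Lie E$. Hence $n_1$ generates $\cN/\cO(1)\cong\cO$. The formula now follows from \eqref{EqChi}.

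ii) Every component is horizontal, so it meets $\ell_c$. Let $P\in\ell_c$ be a closed point other than the vertex, with maximal ideal $\fm_P$ in $\cP$. By Lemma \ref{LemSchottky} iii), the quartic $\chi$ at $P$ does not vanish on the line spanned by $n_1,n_2$. Since $\eps,z$ is a regular sequence, we get $J\in I^4\setminus\fm_PI^4$ in the regular local ring $\cO_{\cP,P}$.

Suppose that $f$ is a local equation of a component passing through $P$ and not containing $\ell_c$. The ideal $I^4\cO_{\cP,P}$ is primary to the ideal of $\ell_c$. Hence $J/f\in I^4$, and $J\in\fm_PI^4$. This is a contradiction.
\end{proof}

\subsection{Vertices of type (I)}
\begin{prop}\label{PropI}
If $\cQ$ has a point of type (I), then $\theta$ is irreducible.
\end{prop}
\begin{proof}
By Lemma \ref{LemNormal}, every component of $\cZ$ cuts $T\cong\cC$ in a divisor through $c$. By Corollary \ref{CorNonzero}, the zero set of $J|_T$ near $c$ is $\cH$. So every component contains $T|_\cH$.

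Let $\nu$ be the valuation of $k(\cC)$ along $\cH$, normalized by $\nu(\eps)=1$. Its value group is $p^{-r}\mathbb Z$. We have shown that every irreducible factor of $\theta$ has a root $s$ with $\nu(s)>0$. By \eqref{EqLeading}, there are exactly four such roots, counted with multiplicity. It suffices to show that one of them has degree $4$ over the completion of $k(\cC)$.

By \eqref{EqChi} and \eqref{EqTangent}, the residues $u$ of the four quotients $s/\eps$ are the roots of
$$\chi_{A_0'}(uzv'+w_1w')\in k(\cH)[u].$$
Let $f$ be the reduced equation of the canonical image of the curve with Jacobian $A_0'$. Thus $\chi_{A'_0}\doteq f$ or $\chi_{A'_0}\doteq f^2$. We claim that $f(uzv'+w_1w')$ is irreducible and separable.

Consider the map $(v,u)\mapsto uzv+w_1w\in\PP^3$. By Section \ref{SecVertex}, it is injective on the set where $v$ is general and $u\neq0$. We have $f(w')\neq0$. So the surface $f(uzv'+w_1w')=0$, over an open subset of $\cH$, injects into the cone over $\{f=0\}$ with apex $\Lie E$. This cone is an irreducible surface. Hence our polynomial is a power of an irreducible one. The line $\overline{v'w'}$ is a general line of $\PP^2$, since $w'$ moves along a line and all directions through $w'$ occur. It therefore meets $\{f=0\}$ transversally, which proves the claim.

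This finishes the proof if the curve is not hyperelliptic. In the hyperelliptic case $f=q$, and a root $s$ generates an extension of residue degree at least $2$. We show that its ramification index is even. At the root, Lemma \ref{LemSchottky} gives
\begin{equation}\label{EqHyp}
q(Z)^2=\vartheta\, G(Z)+O(Z^6),\qquad\nu(Z)=1.
\end{equation}
The residue of $Z/\eps$ is a generic point of the conic, so $\nu(G(Z))=4$. The residue of $\vartheta/\eps$ is a non-zero multiple of $uq(v')+q(w')$.

Suppose that this residue is zero. Substituting $u=-q(w')/q(v')$ in $q(uzv'+w_1w')=0$ gives $q(zw'-w_1v')=0$. But $zw-w_1v$ is the intersection of $\overline{vw}$ with the plane $\PP(\Lie A_0')$. By Section \ref{SecVertex} it is a general point of that plane, so it is not on the conic.

Hence $\nu(\vartheta)=1$, and \eqref{EqHyp} gives $\nu(q(Z))=5/2$. As $p$ is odd, the ramification index is even.
\end{proof}

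\subsection{Vertices of type (II)}
Now let $A_0=E_1\times\cdots\times E_4$ and $v=(z_1,\ldots,z_4)$, with $\sum z_i^{p+1}=0$. Lemma \ref{LemNormal} applies to each factor $E_i$. We write $c_i$ for the corresponding point and $\ell_i$ for the fiber over it.

\begin{lem}\label{LemBranch}
The element $\varphi^*J$ is irreducible in the local ring of $\cP$ at the generic point of $\ell_i$.
\end{lem}
\begin{proof}
Take $i=1$. Give $\varpi$ weight $1$ and $z_1$ weight $p^r$. By Lemma \ref{LemNormal}, the initial form of $J$ is $\chi(\eps n_1+z_1n_2)$. So it suffices to show that the binary quartic $\chi|_\cN$ is irreducible over $k(c_1)(s)$.

Divide it by $s^4$ and specialize to $s=0$. By \eqref{EqChiPhi} and Lemma \ref{LemLine} i), in the coordinates $P_j=Z_j/z_j$ we obtain a non-zero multiple of the restriction of $\Phi(P_2,P_3,P_4)$ to the line
$$m_2P_2+m_3P_3+m_4P_4=0,\qquad m_j=z_j^{p+1},\qquad m_2+m_3+m_4=0.$$
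These lines form the pencil through $(1:1:1)$, a point not on $\{\Phi=0\}$.

The quartic $\{\Phi=0\}$ is irreducible, with birational parametrization $P_j=t_j^{-2}$, where $t_2+t_3+t_4=0$. Projection from $(1:1:1)$ is the map of degree $4$ given by
$$(m_2:m_3:m_4)=\bigl(t_2^3(t_3-t_4):t_3^3(t_4-t_2):t_4^3(t_2-t_3)\bigr).$$
Its monodromy group is transitive and contains a $3$-cycle, so it contains the alternating group. The Hermitian curve is an abelian cover of the pencil. After this base change the monodromy group still contains the Klein four-group, which is transitive. Finally $k(c_1)$ is purely inseparable over the function field of the Hermitian curve. So the specialized quartic is irreducible over $k(c_1)$.
\end{proof}

\begin{prop}\label{PropII}
If $\cQ$ has a point of type (II), then $\theta$ is irreducible.
\end{prop}
\begin{proof}
By Lemma \ref{LemBranch}, exactly one component $\cZ_i$ of $\cZ$ contains $\ell_i$, and it has multiplicity one. Over the local ring $R$ at $c_i$, write $\theta=\theta_i\theta'$, where $\theta_i$ is a primitive equation of $\cZ_i$. The form $\theta'$ is a unit at the generic point of $\ell_i$. By Lemma \ref{LemNormal} i), all coefficients of $\theta_i$ modulo $\varpi$ are therefore divisible by $z_i^4$.

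By \eqref{EqLeading}, the lowest non-zero coefficient of $\theta$ modulo $\varpi$ is a unit times $z_i^4$. So the lowest non-zero coefficient of $\theta'$ modulo $\varpi$ is a unit. By Lemma \ref{LemNormal} ii), we have $\theta'\doteq s^{\deg\theta'}$ modulo $\fm$. Together these facts give
$$\theta'\doteq s^{\deg\theta'}\pmod\varpi.$$
Thus every component other than $\cZ_i$ meets the general line over $\cH$ only in its vertex. On that line $\theta$ has a zero of order $8<8(p-1)$ at the vertex. So $\cZ_i$ is the unique component which meets it elsewhere. In particular $\cZ_1=\cdots=\cZ_4$.

Suppose that there is another component $\cZ'$. It is flat over $D$ at the generic point of $e$. Its fiber over the generic point of $D$ is disjoint from $T$, by Corollary \ref{CorNonzero}. Hence $\cO(T)$ has degree $0$ on its fiber over the generic point of $e$. Since $\cO(T)$ has negative degree on $T|_\Gamma$, this fiber has a component other than $T|_\Gamma$.

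By the first part of the proof, that component cannot dominate $\Gamma$. So it is a line, and by \eqref{EqLeading} it is one of the $\ell_i$. Then $\cZ'=\cZ_i$, a contradiction.
\end{proof}

We can now prove Theorem A.

\begin{thm}\label{ThmMain}
For every $(X,\eta)$, the form $\theta$ is irreducible and separable, and $\varphi(\cP)\cap\cT$ is irreducible of dimension $3$. Its general point has $a$-number $1$, and the intersection is transversal there. After forgetting level structures, this gives a bijection from the isomorphism classes of pairs $(X,\eta)$ to the components of $\cM_4^{\rm ss}$.
\end{thm}
\begin{proof}
The form $\theta$ is irreducible by Propositions \ref{PropGood}, \ref{PropI} and \ref{PropII}. It is separable because its degree is prime to $p$. By Proposition \ref{PropVertical}, the divisor $\cZ$ is irreducible. So is its image $\varphi(\cP)\cap\cT$, which is a divisor in $\varphi(\cP)$.

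A general point of $\cZ$ lies on a general line and is not its vertex. By Proposition \ref{PropParam} it has $a$-number $1$. Hence it is indecomposable, and it is the Jacobian of a smooth curve. The closed Newton strata are smooth at supersingular points with $a$-number $1$ \cite[Section 3]{Oo1}, and $J$ has a simple zero along the line. This gives transversality.

The Torelli map is a homeomorphism from $\cM_4$ onto the indecomposable part of the Torelli locus. By Proposition \ref{PropParam} iii), every component of $\cM_4^{\rm ss}$ therefore comes from some $(X,\eta)$. By part i) of that proposition, a general point of the component determines $(X,\eta)$.
\end{proof}

\section{The other Newton strata}
There are eight closed Newton strata in $\cA_4$. Five are the loci of $p$-rank at most $f$, of dimension $6+f$. The others are the stratum with slopes $0,\frac12,1$ and $p$-rank one, of dimension $6$, the stratum $\cW_{1/3}$ with slopes $\frac13,\frac12,\frac23$, of dimension $5$, and $\cS_4$. All except $\cS_4$ are irreducible \cite{CO}. Theorem B follows from the next statement.

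\begin{thm}\label{ThmOther}
Let $\cW\neq\cS_4$ be a closed Newton stratum. Then $\cW\cap\cT$ is irreducible of dimension $\dim\cW-1$. Its general point is indecomposable and has the generic Newton polygon of $\cW$.
\end{thm}
\begin{proof}
Since $\cW$ contains $\cS_4$, it is not contained in $\cT$. So every component $Z$ of $\cW\cap\cT$ has dimension $\dim\cW-1$. The same holds for the smaller strata, which gives the assertion on the Newton polygon.

\emph{Step 1: $Z$ has a supersingular point.} The Ekedahl--Oort stratification extends to a stratification of the minimal compactification with affine strata \cite{Box,GK}. By the list above, the stratum containing the generic point of $Z$ has dimension at most $\dim\cW+1=\dim Z+2$. In a complete variety of positive dimension, the complement of a dense affine open set is non-empty of pure codimension one. Starting from the closure of $Z$ and applying this $\dim Z$ times, we reach a point in a stratum of dimension at most $2$. These strata have final types $(0,0,1,1)$, $(0,0,0,1)$ and $(0,0,0,0)$. They do not meet the boundary, and they are supersingular \cite{CO,Oo2}.

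\emph{Step 2: $Z$ contains components of the two smallest strata.} By the purity theorem \cite{dJO}, the Newton polygon jumps in pure codimension one. So there is a chain $Z=Z_0\supset\cdots\supset Z_m$ of subvarieties through the supersingular point, with $Z_m\subset\cS_4$, in which each step has codimension one and changes the generic Newton polygon. By dimension, each $Z_j$ is a component of the intersection of $\cT$ with a stratum of dimension $\dim\cW-j$. Thus $Z_m$ is a component of $\cS_4\cap\cT$, and $Z_{m-1}$ is a component of $\cW_{1/3}\cap\cT$. In particular the general point of $Z$ is indecomposable.

\emph{Step 3: the case $\cW=\cW_{1/3}$.} Let $\cW^\circ$ be the open set where $a=1$. By Lemma \ref{LemLine} iv), one line passes through each of its points. After a Frobenius pullback these lines form a family, on which $J$ is a binary form $\Theta$.

The stratum $\cW$ is smooth at the generic point of a component $\varphi(\cP)$ of $\cS_4$. There $\Theta$ specializes to $\theta$. Up to purely inseparable extensions, the residue field is $k(\cP)$, which is purely transcendental over $k(\cC)$. So the specialization is irreducible by Theorem \ref{ThmMain}, and $\Theta$ is irreducible by Gauss's lemma.

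Let $U\subset\cW^\circ$ be the open set of points whose line is not contained in $\cT$. The zero scheme of $\Theta$ is finite and flat over $U$, hence irreducible. Its image under the moduli map of the lines is an irreducible subset of $\cW\cap\cT$ containing $U\cap\cT$. By Step 2 and Theorem \ref{ThmMain}, every component $Z$ meets $U$. So $\cW\cap\cT$ is irreducible.

\emph{Step 4: the general case.} By Steps 2 and 3, every component of $\cW\cap\cT$ contains $\cW_{1/3}\cap\cT$, and hence $\cS_4\cap\cT$. At a general point of a component of $\cS_4\cap\cT$, the stratum $\cW$ is smooth, and $J$ has a simple zero along a line contained in $\cW$. Thus $\cW\cap\cT$ is smooth at that point, and it has only one component.
\end{proof}

\end{document}
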